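\documentclass[a4paper,reqno,11pt]{article}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\e{\mathrm e}\def\i{\mathrm i}\def\d{\mathrm d}
\def\ep{\varepsilon}\def\Ai{\mathrm{Ai}}\def\tr{\operatorname{tr}}
\def\E{\mathcal E}\def\P{\mathcal P}
\def\be{\begin{equation}}\def\ee{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoremintro}{Theorem}
\renewcommand\thetheoremintro{\Roman{theoremintro}}
\numberwithin{equation}{section}

\begin{document}
\title{Universality of the finite-temperature Airy point process\\ for interacting fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The finite-temperature discrete Bessel point process is the thermal state of free lattice fermions in a linear potential, and its edge limit is the finite-temperature Airy point process. We prove that this limit persists in a general slowly varying potential and under any finite-range interaction satisfying a stability condition. This includes every repulsive interaction, however strong, and no integrability is assumed. At zero temperature we obtain the Tracy--Widom law for the last particle, as predicted by St\'ephan for the XXZ chain in a slowly varying field, for all $\Delta>-1$. The local result holds in every dimension and includes the real-time dynamics. For an interacting version of the cylindric Plancherel process, we show that the longest rows converge, in finite-dimensional distributions, to the Airy line ensemble or to its finite-temperature analogue. The proof is variational.
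\end{abstract}

\section{Introduction and results}

\subsection{The finite-temperature discrete Bessel point process and its edge limit}

Let $L>0$, $u\in[0,1)$, and consider the determinantal point process on $\Z'=\Z+\frac12$ with kernel
\be\label{eq:Bessel}
K^{\sf Be}(a,b)=\sum_{l\in\Z'}\frac{\mathrm J_{a+l}(2L)\,\mathrm J_{b+l}(2L)}{1+u^l}.
\ee
Up to an independent shift, it encodes a random partition with the cylindric Plancherel distribution~\cite{Bor,BB}. Cafasso and Ruzza~\cite{CR} proved that the law of its largest particle solves a reduction of the 2D Toda equation and a discrete integro-differential Painlev\'e~II equation. Its lower tail is computed in~\cite{CMR}.

If $u=\e^{-\beta L^{-1/3}}$ and $L\to\infty$, the particles near $2L$, rescaled by $L^{1/3}$, converge~\cite{BB} to the \emph{finite-temperature Airy point process}. Its kernel and last particle distribution are
\be\label{eq:Airy}
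K_\beta(r,r')=\int_\R\frac{\Ai(r+y)\Ai(r'+y)}{1+\e^{-\beta y}}\,\d y,\qquad F_\beta(s)=\det(1-K_\beta)_{L^2(s,\infty)}.
\ee
For $\beta=\infty$, $F_\beta$ is the Tracy--Widom distribution and the limit is that of~\cite{BDJ,BOO,J1,Ok}. For $\beta<\infty$, $F_\beta$ appeared in~\cite{J2} and governs the Kardar--Parisi--Zhang equation. It is characterized by the integro-differential Painlev\'e~II equation~\cite{ACQ}, and $\partial_x^2\log F_{t^{-2/3}}(-xt^{-1/3})+\frac x{2t}$ solves the Korteweg--de\,Vries equation~\cite{CCR}.

These results rest on a free-fermion structure. The function $a\mapsto\mathrm J_{a+l}(2L)$ is an eigenfunction of $f(a)\mapsto af(a)-Lf(a+1)-Lf(a-1)$ with eigenvalue $-l$. Hence \eqref{eq:Bessel} describes \emph{non-interacting} fermions in thermal equilibrium in a linear potential. We ask whether \eqref{eq:Airy}, with its integrable equations, still describes the edge when the fermions interact.

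For free fermions in general traps, edge universality is studied in~\cite{DLMS,DL}. St\'ephan~\cite{St} predicted that the Tracy--Widom law survives interactions in the ground state, because the gas is dilute at its edge, and he supported this numerically. The rigorous results on dilute interacting gases in~\cite{ARS,LS} concern the total energy and do not resolve single particles. Airy limits are known for some interacting models with exact formulas, most recently for the domain-wall six-vertex model~\cite{LZ}. We know of no earlier proof for a trapped quantum gas with a fixed local interaction. (Fronts of the XXZ chain \emph{out of} equilibrium are a different problem, see~\cite{St,STW,Kr}.)

\subsection{Interacting fermions in a slowly varying potential}

Let $c_x$, $x\in\Z^d$, be fermionic annihilation operators. Put $n_x=c_x^*c_x$, $c(f)=\sum_x\overline{f(x)}c_x$, and $c_Y=\prod_{y\in Y}c_y$ in lexicographic order. Fix $b\ge1$ and $I=\{-b,\dots,b\}^d$. The kinetic energy and the interaction are
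\be
T=\sum_x\sum_{j=1}^d(c_{x+\mathbf e_j}-c_x)^*(c_{x+\mathbf e_j}-c_x),\qquad W=\sum_xW_x,\qquad W_x=\sum_{\substack{Y,Y'\subset I\\|Y|=|Y'|\ge2}}w(Y,Y')\,c_{x+Y}^*c_{x+Y'},
\ee
with $w(Y,Y')=\overline{w(Y',Y)}$. We make one assumption on $W$.
\begin{itemize}
\item[(S)] \emph{There is $\delta>0$ such that $T+W\ge\delta T$ on states with finitely many particles.}
\end{itemize}
It holds for every $W\ge0$. The XXZ chain corresponds to $d=1$ and $W=2\Delta\sum_xn_xn_{x+1}$. Since each bond term of $T$ is at least $2n_xn_{x+1}$, (S) holds for all $\Delta>-1$. For $\Delta<-1$ the ground state is a domain wall and no Airy edge is expected~\cite{St}.

For small $\ep>0$, let $\Lambda\subset\Z^d$ be any finite set containing $\{|x|_\infty\le\ep^{-2}\}$. We set $c_x=0$ for $x\notin\Lambda$ and work on the Fock space over $\ell^2(\Lambda)$, with
\be\label{eq:H}
H=\ep^{-2}(T+W)+\sum_xv_\ep(\ep x)\,n_x+H_\partial .
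\ee
Here $H_\partial$ is an arbitrary even self-adjoint polynomial in the $c_x,c_x^*$ with $|x|_\infty>\ep^{-2}$. The potential includes the chemical potential and satisfies the following.
\begin{itemize}
\item[(V)] \emph{The real functions $v_\ep$ converge locally uniformly on $\R^d$ to a continuous function $v$, and $v_\ep(r)\ge-C(1+|r|^2)$ for $|r|_\infty\le\ep^{-1}$.}
\end{itemize}
Then $h=-\nabla^2+v$ is essentially self-adjoint on $C_c^\infty(\R^d)$, by~\cite[Theorem X.38 and its corollary]{RS}.

Let $\rho_\ep=\e^{-\beta_\ep H}/\tr\e^{-\beta_\ep H}$. We allow $\beta_\ep=\infty$, in which case $\rho_\ep$ is any density matrix on the lowest eigenspace of $H$. Measuring all the $n_x$ in the state $\rho_\ep$ produces a random set $\mathcal X_\ep\subset\Lambda$. We also write
\[
\alpha_t(X)=\e^{\i tH}X\e^{-\i tH},\qquad a_\ep(f)=c(J_\ep f),\qquad (J_\ep f)(x)=\ep^{-d/2}\int_{\ep x+[0,\ep)^d}f,\quad x\in\Lambda .
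\]
Finally, let $K=(1+\e^{\beta h})^{-1}$, or $K=\mathbf 1_{(-\infty,0)}(h)$ if $\beta=\infty$. Let $\omega$ be the quasi-free state on the canonical anticommutation relations over $L^2(\R^d)$ given by
\be\label{eq:Wick}
\omega\bigl(a^*(f_n)\cdots a^*(f_1)a(g_1)\cdots a(g_m)\bigr)=\delta_{n,m}\det\bigl[\langle g_i,Kf_j\rangle\bigr]_{i,j=1}^n .
\ee
The symbol $a^\#$ stands for $a$ or $a^*$.

\begin{framed}
\begin{theoremintro}\label{thm:1}
Assume {\rm(S)} and {\rm(V)}, and let $\beta_\ep\to\beta\in(0,\infty]$ as $\ep\to0$. If $\beta=\infty$, assume that $0$ is not an eigenvalue of $h$.
\begin{itemize}
\item[(i)] For all $f_j\in L^2(\R^d)$ and $t_j\in\R$,
\[
\lim_{\ep\to0}\tr\Bigl[\rho_\ep\,\alpha_{t_1}\bigl(a_\ep^\#(f_1)\bigr)\cdots\alpha_{t_{2n}}\bigl(a_\ep^\#(f_{2n})\bigr)\Bigr]=\omega\bigl(a^\#(\e^{\i t_1h}f_1)\cdots a^\#(\e^{\i t_{2n}h}f_{2n})\bigr).
\]
\item[(ii)] The operator $K$ is locally trace-class, and $\ep\mathcal X_\ep$ converges in law to the determinantal point process with kernel $K$.
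\end{itemize}
\end{theoremintro}
\end{framed}

We prove this in Section~\ref{sec:4}. The main example is the boundary of a trapped gas. Let $V(0)=0$, let $V$ be differentiable at $0$ with $|\nabla V(0)|=1$, and put
\be\label{eq:trap}
L=\ep^{-3},\qquad v_\ep(r)=\ep^{-2}V(\ep^2r),\qquad\text{so that}\qquad\ep^2(H-H_\partial)=T+W+\sum_xV(x/L)\,n_x .
\ee
Then (V) holds with $v(r)=\nabla V(0)\cdot r$, and $h$ has no eigenvalues. For $d=1$ and $V'(0)=1$, the generalized eigenfunctions of $h$ are $\Ai(r+y)$, with eigenvalue $-y$. Thus $K=K_\beta$.

\begin{framed}
\begin{theoremintro}\label{thm:2}
Let $d=1$, assume {\rm(S)}, and let $\beta_\ep\to\beta\in(0,\infty]$. In \eqref{eq:trap}, suppose that $V'(0)=1$, that $V(x/L)\ge c_0x/L$ for some $c_0>0$ and all $x\ge0$ in $\Lambda$, and that $H_\partial$ involves only negative sites. Let $x_1>x_2>\cdots$ be the points of $\mathcal X_\ep$. Then, for each $k$, $L^{-1/3}(x_1,\dots,x_k)$ converges in law to the $k$ largest points of the process with kernel $K_\beta$. In particular,
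\be
\lim_{L\to\infty}\mathbb P\bigl(x_1\le sL^{1/3}\bigr)=F_\beta(s),\qquad s\in\R .
\ee
\end{theoremintro}
\end{framed}

Section~\ref{sec:5} contains the proof. Neither the centering nor the scale depends on $W$. For the XXZ chain and $\beta=\infty$, they are the ones predicted in~\cite[Section 2.2]{St}.

\subsection{An interacting cylindric Plancherel process}

Let $d=1$, let $W=\sum_x\sum_{k=1}^bU(k)n_xn_{x+k}$ satisfy (S), and put $\bar U=\sum_kU(k)$. For $\lambda$ in the set $\mathbb Y$ of partitions, let $n_x(\lambda)$ be the indicator of $x\in\{\lambda_i-i+1\}_{i\ge1}$. On $\ell^2(\mathbb Y)$ define
\be
\mathsf H=|\lambda|-L\mathsf A+L\mathsf W(\lambda),\qquad\mathsf W(\lambda)=\sum_{k}U(k)\sum_x\bigl(n_x(\lambda)n_{x+k}(\lambda)-n_x(\emptyset)n_{x+k}(\emptyset)\bigr),
\ee
where $\mathsf A$ is the adjacency matrix of the Young graph. For the XXZ interaction, $\mathsf W(\lambda)$ is $-2\Delta$ times the number of distinct parts of $\lambda$. Given $\beta_L>0$, we define a stationary process $\lambda(s)$ of period $\beta_L$ by
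\be\label{eq:process}
\mathbb P\bigl(\lambda(s_j)=\lambda^j,\ 1\le j\le n\bigr)\propto\prod_{j=1}^n\e^{-(s_{j+1}-s_j)L^{-1/3}\mathsf H}(\lambda^j,\lambda^{j+1}),
\ee
where $s_1<\dots<s_n<s_{n+1}=s_1+\beta_L$ and $\lambda^{n+1}=\lambda^1$. For $\beta_L=\infty$ we take the limit of these laws.

The one-time law is proportional to the diagonal of $u^{\mathsf H}$, with $u=\e^{-\beta_LL^{-1/3}}$. For $U=0$, write $\mathsf A=\mathsf a+\mathsf a^*$, where $\mathsf a^*$ adds a box. Then $[\mathsf a,\mathsf a^*]=1$ gives $u^{\mathsf H}\propto\e^{L(1-u)\mathsf a^*}u^{|\lambda|}\e^{L(1-u)\mathsf a}$, and we recover the cylindric Plancherel measure.

\begin{framed}
\begin{theoremintro}\label{thm:3}
Let $L\to\infty$ and $\beta_L\to\beta\in(0,\infty]$. For all $k$ and $s_1<\dots<s_n<s_1+\beta$, the vector
\be
\Bigl(L^{-1/3}\bigl(\lambda_i(s_j)-(2+\bar U)L\bigr)\Bigr)_{1\le i\le k,\ 1\le j\le n}
\ee
converges in law to a limit which does not depend on $U$. For $n=1$ the limit is the law of the $k$ largest points of the process with kernel $K_\beta$.
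\end{theoremintro}
\end{framed}

This is proved in Section~\ref{sec:6}. The multi-time limit is therefore the one known for $U=0$. It is the Airy line ensemble if $\beta=\infty$~\cite{PS,BO}, and its periodic finite-temperature version otherwise~\cite{LMS,BB}.

\begin{remark}\rm
We treat spinless lattice fermions with finite-range interactions, and we obtain no rate of convergence. Theorems~\ref{thm:1} and~\ref{thm:2} are grand-canonical. The continuum Lieb--Liniger gas, also discussed in~\cite{St}, is not covered.
\end{remark}

\subsection{Organization of the rest of the paper}

Section~\ref{sec:2} compares the free energy of a state with that of the state obtained by removing some particles. The tool is localization in Fock space~\cite{DG,Lew}. In Section~\ref{sec:3} we combine this with Widman's hole-filling device from elliptic regularity~\cite{Wid}. Removing all particles in a region bounds the local kinetic energy. Removing only the fast ones shows that close pairs of particles are negligible. In Section~\ref{sec:4} we deduce that the local dynamics becomes free, and we identify the state by Gaudin's derivation of Wick's rule~\cite{Gau}. Sections~\ref{sec:5} and~\ref{sec:6} deal with Theorems~\ref{thm:2} and~\ref{thm:3}.

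\section{Preliminaries on fermionic states}\label{sec:2}

From now on $\ep$ is small. Constants $C,c>0$ do not depend on $\ep$. In Sections~\ref{sec:2} and~\ref{sec:3} they depend only on $d$, $W$, the constant in (V), and a lower bound for $\beta_\ep$, unless a subscript indicates otherwise.

Operators $\xi$ on Fock space form a Hilbert space with the Hilbert--Schmidt norm $\|\cdot\|_2$. To $\xi$ we attach the function $\psi(x)=c_x\xi$ with values in this space. Operators on $\ell^2(\Z^d)$ act on the variable $x$, and $\|\psi\|^2=\sum_x\|\psi(x)\|_2^2$. Functions on $\R^d$ act by multiplication, evaluated at $\ep x$. Let $\nabla_j\psi(x)=\ep^{-1}(\psi(x+\mathbf e_j)-\psi(x))$ and $\Omega_R=[-R,R]^d$, and define
\[
\E_\xi(R)=\sum_{\ep x\in\Omega_R}\bigl(\|\psi(x)\|_2^2+\|\nabla\psi(x)\|_2^2\bigr),\qquad p_\xi(x)=\ep^{-2}\!\!\sum_{y,z\in x+I}\!\!\|c_yc_z\xi\|_2^2,\qquad\P_\xi(R)=\sum_{\ep x\in\Omega_R}p_\xi(x).
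\]
These depend only on $\xi\xi^*$. For a state $\rho$ we take $\xi=\rho^{1/2}$ and use $\rho$ as the subscript. Then $\ep^{-2}\tr\rho T=\|\nabla\psi\|^2$, and the matrix $\gamma(x,y)=\tr\rho\,c_y^*c_x$ satisfies $0\le\gamma\le1$ and $\|A\psi\|^2=\tr A\gamma A^*$.

Each monomial of $W_x$ has at least two annihilators and two creators, and $c_yc_z=c_y(c_z-c_y)$. Hence
\be\label{eq:pair}
\ep^{-2}|\langle\xi,W_x\xi'\rangle|\le C\,p_\xi(x)^{1/2}p_{\xi'}(x)^{1/2},\qquad p_\xi(x)\le C\sum_{y\in x+I}\|\nabla\psi(y)\|_2^2 .
\ee
Let $S(\rho)=-\tr\rho\log\rho$ and $s(\nu)=-\nu\log\nu-(1-\nu)\log(1-\nu)$.

\begin{lemma}\label{lem:loc}
Let $A$ be a contraction on $\ell^2(\Lambda)$ and $\rho$ a state. There is a state $\rho_A$ in which the expectation of a normally ordered monomial equals the expectation in $\rho$ of the same monomial with each $c_x$ replaced by $(Ac)_x=\sum_yA(x,y)c_y$. Moreover $S(\rho)-S(\rho_A)\le\sum_js(\nu_j)$, where the $\nu_j$ are the eigenvalues of $D\gamma D$ and $D=(1-A^*A)^{1/2}$.
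\end{lemma}
\begin{proof}
The isometry $f\mapsto Af\oplus Df$ induces an isometry $\Gamma$ of Fock spaces with $c(g\oplus g')\Gamma=\Gamma c(A^*g+Dg')$. The target is the tensor product of two copies of the original Fock space. Let $\rho_A$ and $\rho'$ be the two marginals of $\Gamma\rho\Gamma^*$. Then $\rho_A$ has the stated property, and $\rho'$ has one-particle density matrix $D\gamma D$. Subadditivity of entropy gives $S(\rho)\le S(\rho_A)+S(\rho')$. Applied to the eigenmodes of $D\gamma D$, it also gives $S(\rho')\le\sum_js(\nu_j)$.
\end{proof}

\begin{lemma}\label{lem:ent}
Let $0\le\chi\le1$ be supported in $\Lambda'\subset\Lambda$, let $q\ge0$ be a function on $\Lambda'$, and let $\tau>0$, $m\ge0$. For every state $\rho$,
\be\label{eq:Pauli}
m\|\chi\psi\|^2\le\tau\|\nabla(\chi\psi)\|^2+Cm(m/\tau)^{d/2}\ep^d|\Lambda'| .
\ee
If $A$ is a contraction with $1-A^*A\le2\chi^2$, then
\be\label{eq:ent}
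S(\rho)-S(\rho_A)\le2\tau\bigl(\|\nabla(\chi\psi)\|^2+\|q^{1/2}\chi\psi\|^2\bigr)+m\langle\psi,(1-A^*A)\psi\rangle+C\e^{-m}\tau^{-d/2}\ep^d\sum_{x\in\Lambda'}\e^{-\tau q(x)} .
\ee
\end{lemma}
\begin{proof}
Let $\ell_1\le\ell_2\le\cdots$ be the eigenvalues of the compression of $\nabla^*\nabla+q$ to $\ell^2(\Lambda')$. The Golden--Thompson inequality and the heat kernel bound $\e^{-\tau\nabla^*\nabla}(x,x)\le C\tau^{-d/2}\ep^d$ give
\[
\sum_j\e^{-\tau\ell_j}\le C\tau^{-d/2}\ep^d\sum_{x\in\Lambda'}\e^{-\tau q(x)}.
\]
Let $1\ge\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $\chi\gamma\chi$. Then $\sum_j\ell_j\mu_j\le\|\nabla(\chi\psi)\|^2+\|q^{1/2}\chi\psi\|^2$.

For \eqref{eq:Pauli}, take $q=0$ and use $(m-\tau\ell_j)\mu_j\le m\e^{-\tau\ell_j/m}$. For \eqref{eq:ent}, note that $\gamma^{1/2}D^2\gamma^{1/2}\le2\gamma^{1/2}\chi^2\gamma^{1/2}$, so $\nu_j\le2\mu_j$ when both are in decreasing order. Now apply $s(\nu)\le y\nu+\e^{-y}$ with $\nu=\nu_j$ and $y=\tau\ell_j+m$, and use $\sum_j\nu_j=\|D\psi\|^2$.
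\end{proof}

The state $\rho_\ep$ minimizes the free energy $\mathcal F(\rho)=\tr\rho H-\beta_\ep^{-1}S(\rho)$.

\begin{lemma}\label{lem:basic}
Let $\mathcal F(\rho)\le\mathcal F(\rho_\ep)+E$. Let $A,B$ be contractions on $\ell^2(\Lambda)$ with $(Ac)_x=c_x$ at all sites involved in $H_\partial$. Then
\be\label{eq:basic}
\delta\|\nabla B\psi\|^2+\mathcal V\le\mathcal T+\mathcal W+\beta_\ep^{-1}\bigl(S(\rho)-S(\rho_A)\bigr)+E,
\ee
where
\[
\mathcal V=\langle\psi,v_\ep\psi\rangle-\langle A\psi,v_\ep A\psi\rangle,\qquad\mathcal T=\|\nabla A\psi\|^2+\|\nabla B\psi\|^2-\|\nabla\psi\|^2,\qquad\mathcal W=\ep^{-2}\tr\bigl[(\rho_A+\rho_B-\rho)W\bigr].
\]
\end{lemma}
\begin{proof}
We have $\mathcal F(\rho)-\mathcal F(\rho_A)\le E$, and $H_\partial$ has the same expectation in $\rho$ and $\rho_A$. Therefore
\[
E+\beta_\ep^{-1}\bigl(S(\rho)-S(\rho_A)\bigr)\ge\tr(\rho-\rho_A)H=\mathcal V-\mathcal T-\mathcal W+\ep^{-2}\tr\rho_B(T+W).
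\]
By (S), the last term is at least $\delta\|\nabla B\psi\|^2$.
\end{proof}

\section{Local energy estimates}\label{sec:3}

For $R\ge1$, let $\chi:\R^d\to[0,1]$ be smooth, equal to $1$ on $\Omega_{R+1}$, and supported in $\Omega_{R+2}$, with derivatives bounded uniformly in $R$.

\begin{proposition}\label{prop:E}
If $\mathcal F(\rho)\le\mathcal F(\rho_\ep)+E$, then $\E_\rho(R)\le C(R^{2d+2}+E)$ for $1\le R\le\frac1{2\ep}$.
\end{proposition}
\begin{proof}
Let $R+3\le\ep^{-1}$ and use Lemma~\ref{lem:basic} with $A=1-\chi^2$ and $B=\chi$.

If $\chi\equiv1$ or $\chi\equiv0$ on $\ep(x+I)$, the site $x$ contributes nothing to $\mathcal T$ or $\mathcal W$. For the other sites, $\ep(x+I)\subset\Omega_{R+3}\setminus\Omega_R$. Since $p_{\rho_A},p_{\rho_B}\le p_\rho$, the Leibniz rule and \eqref{eq:pair} give
\be\label{eq:annulus}
\mathcal W\le C\bigl(\P_\rho(R+3)-\P_\rho(R)\bigr),\qquad\mathcal T+\mathcal W\le C\bigl(\E_\rho(R+3)-\E_\rho(R)\bigr).
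\ee
We have $\chi^2\le1-A^2\le2\chi^2$, so (V) gives $\mathcal V\ge-CR^2\|\chi\psi\|^2$. Then \eqref{eq:Pauli}, with $\tau=\delta/4$ and $m=CR^2+1$, yields
\[
\mathcal V\ge\|\chi\psi\|^2-\tfrac\delta4\|\nabla(\chi\psi)\|^2-CR^{2d+2}.
\]
By \eqref{eq:ent}, with $q=0$, $m=0$ and $\tau$ a small constant, the entropy term in \eqref{eq:basic} is at most $\frac\delta4\|\nabla(\chi\psi)\|^2+CR^d$. As $\E_\rho(R)\le\|\chi\psi\|^2+\|\nabla(\chi\psi)\|^2$, we obtain
\[
\E_\rho(R)\le C_1\bigl(\E_\rho(R+3)-\E_\rho(R)+R^{2d+2}+E\bigr).
\]
With $\theta=C_1/(1+C_1)<1$, this implies $\E_\rho(R)\le\theta\,\E_\rho(R+3)+R^{2d+2}+E$. Starting from $R\le\frac1{2\ep}$, we may iterate at least $c/\ep$ times. The last term is negligible, because $\|c_x\|\le1$ gives $\E_\rho(\ep^{-1})\le C\ep^{-2d-2}$.
\end{proof}

By \eqref{eq:pair} it follows that $\P_{\rho_\ep}(R)$ is bounded. The key point is that it vanishes in the limit.

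\begin{proposition}\label{prop:P}
For every $R$, $\P_{\rho_\ep}(R)\to0$ as $\ep\to0$.
\end{proposition}
\begin{proof}
Let $\rho=\rho_\ep$. Fix $R\ge1$ and $\kappa\in(0,\frac14)$, and put $N=\lceil\kappa/\ep\rceil$. Let $P$ be the convolution with the positive-definite probability kernel $\prod_{j=1}^dN^{-1}(1-|x_j|/N)_+$, and let $Q=1-P$. Then $0\le Q\le1$, $Q$ commutes with $\nabla$, and for $\ep\le\kappa$ and $y,z\in x+I$,
\be\label{eq:moll}
\|Qf\|\le C\kappa\|\nabla f\|,\qquad\|P\mathbf 1_y\|\le C_\kappa\ep^{d/2},\qquad\|P(\mathbf 1_y-\mathbf 1_z)\|\le C_\kappa\ep^{d/2+1}.
\ee
We use Lemma~\ref{lem:basic} with $E=0$ and
\[
A=1-\chi Q\chi,\qquad B=Q\chi .
\]
Note that $A^*A+B^*B\le1-2\chi(Q-Q^2)\chi\le1$ and $1-A^*A\le2\chi Q\chi\le2\chi^2$.

\smallskip
\emph{The one-particle terms.} By \eqref{eq:moll} and Proposition~\ref{prop:E}, $\|Q\chi\psi\|\le C_R\kappa$. Hence
\[
|\mathcal V|\le C_R\kappa,\qquad\langle\psi,(1-A^*A)\psi\rangle\le C_R\kappa .
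\]
Taking $q=0$, $\tau=\kappa^{1/2}$ and $m=\kappa^{-1/2}$ in \eqref{eq:ent} gives $S(\rho)-S(\rho_A)\le C_R\kappa^{1/2}$.

Next, let $\mathsf s_jf(x)=f(x+\mathbf e_j)$. Then
\[
[\nabla_j,B]=Q(\nabla_j\chi)\mathsf s_j,\qquad[\nabla_j,A]=-(\nabla_j\chi)\mathsf s_jQ\chi-\chi Q(\nabla_j\chi)\mathsf s_j .
\]
By \eqref{eq:moll} and Proposition~\ref{prop:E}, both commutators send $\psi$ to a function of norm at most $C_R\kappa$, supported in $\Omega_{R+3}$. On this cube, $A\nabla\psi$ and $B\nabla\psi$ have norm at most $C_R$. Since $\|A\nabla\psi\|^2+\|B\nabla\psi\|^2\le\|\nabla\psi\|^2$, we get $\mathcal T\le C_R\kappa$.

\smallskip
\emph{The interaction.} Let $X=A$ or $X=B$. Correspondingly, let $\tilde c_y=(1-\chi^2(\ep y))c_y$ or $\tilde c_y=\chi(\ep y)c_y$. Then $(Xc)_y=\tilde c_y+b_y$, where $b_y$ is a linear combination of annihilators which vanishes unless $\ep y\in\Omega_{R+5/2}$. By \eqref{eq:moll}, the operator norms satisfy
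\[
\|b_y\|\le C_\kappa\ep^{d/2},\qquad\|b_y-b_z\|\le C_\kappa\ep^{d/2+1}\qquad(y,z\in x+I).
\]
We claim that for each $Y\subset I$ with $|Y|\ge2$,
\be\label{eq:claim}
\sum_x\bigl\|\bigl((Xc)_{x+Y}-\tilde c_{x+Y}\bigr)\rho^{1/2}\bigr\|_2^2\le C_{R,\kappa}\,\ep^{d+2}.
\ee
Only the $O(\ep^{-d})$ sites with $\ep x\in\Omega_{R+3}$ contribute. For $x+Y=\{y,z\}$, anticommutativity gives
\[
(Xc)_y(Xc)_z-\tilde c_y\tilde c_z=-(b_z-b_y)\tilde c_y+b_y(\tilde c_z-\tilde c_y)+b_y(b_z-b_y).
\]
Applied to $\rho^{1/2}$, the right-hand side has squared norm at most
\[
C_\kappa\ep^{d+2}\Bigl(\ep^d+\sum_{y'\in x+I}\bigl(\|\psi(y')\|_2^2+\|\nabla\psi(y')\|_2^2\bigr)\Bigr),
\]
and Proposition~\ref{prop:E} gives \eqref{eq:claim}. For $|Y|>2$, keep two factors $y,z$ on the right. The product of the other factors has operator norm at most $1$, and it changes by at most $C_\kappa\ep^{d/2}$ when $Xc$ is replaced by $\tilde c$. So \eqref{eq:claim} follows from the case of pairs and from $\P_\rho(R+3)\le C_R$.

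By \eqref{eq:claim} and the Cauchy--Schwarz inequality, $\mathcal W$ differs by at most $C_{R,\kappa}\ep^{d/2}$ from the quantity $\mathcal W$ in the proof of Proposition~\ref{prop:E}. So the first inequality in \eqref{eq:annulus} holds up to this error. Also, by \eqref{eq:pair} for $\rho_B$ and by \eqref{eq:claim},
\[
\|\nabla B\psi\|^2\ge c\,\P_{\rho_B}(R)\ge\tfrac c2\,\P_\rho(R)-C_{R,\kappa}\ep^d .
\]

\smallskip
\emph{Conclusion.} Inserting these bounds in \eqref{eq:basic} gives
\[
\P_\rho(R)\le C_2\bigl(\P_\rho(R+3)-\P_\rho(R)\bigr)+C_R\kappa^{1/2}+C_{R,\kappa}\ep^{d/2},
\]
with $C_2$ independent of $R$ and $\kappa$. Move $C_2\P_\rho(R)$ to the left, let $\ep\to0$, and then let $\kappa\to0$. The function $\bar\P(R)=\limsup_{\ep\to0}\P_{\rho_\ep}(R)$ satisfies
\[
\bar\P(R)\le\frac{C_2}{1+C_2}\,\bar\P(R+3).
\]
By \eqref{eq:pair} and Proposition~\ref{prop:E} it grows at most polynomially. Hence it is zero.
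\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:4}

\subsection{The local dynamics}

Let $\phi(f)=a_\ep(f)+a_\ep^*(f)$. This operator is self-adjoint and $\phi(f)^2=\|J_\ep f\|^2$. Moreover $2a_\ep^*(f)=\phi(f)-\i\phi(\i f)$.

\begin{lemma}\label{lem:phi}
Let $g\in C_c^\infty(\R^d)$ and $\xi'=\phi(g)\xi$. Then
\[
\E_{\xi'}(R)\le C_g\bigl(\E_\xi(R)+\|\xi\|_2^2\bigr),\qquad\P_{\xi'}(R)\le C_g\bigl(\P_\xi(R)+\ep^d\E_\xi(R+1)\bigr).
\]
The constant is uniform on bounded subsets of finite-dimensional subspaces of $C_c^\infty(\R^d)$.
\end{lemma}
\begin{proof}
Put $g_\ep=J_\ep g$. Both $g_\ep$ and $\nabla g_\ep$ are $O(\ep^{d/2})$ and are supported on $O(\ep^{-d})$ sites. The bounds follow from
\begin{align*}
c_x\phi(g)&=-\phi(g)c_x+g_\ep(x),\\
c_yc_z\phi(g)&=\phi(g)c_yc_z+g_\ep(z)(c_y-c_z)+\bigl(g_\ep(z)-g_\ep(y)\bigr)c_z .\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:dyn}
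Let $f_1,\dots,f_n\in L^2(\R^d)$ and $X(t)=\phi(\e^{\i th}f_1)\cdots\phi(\e^{\i th}f_n)$. For every $t\in\R$,
\[
\bigl\|\bigl(\alpha_t(X(0))-X(t)\bigr)\rho_\ep^{1/2}\bigr\|_2\to0,\qquad\ep\to0 .
\]
\end{proposition}
\begin{proof}
We may assume $f_j\ne0$. We take $t>0$, the other case being identical. For small $\eta>0$, choose piecewise linear paths $g_j:[0,t]\to C_c^\infty(\R^d)$ with
\[
\|g_j(s)-\e^{\i sh}f_j\|\le\eta,\qquad\|g_j'(s)-\i hg_j(s)\|\le\eta .
\]
To construct them, replace $f_j$ by a nearby vector in the domain of $h$ and take a fine partition of $[0,t]$. Approximate the orbit at the nodes in graph norm, using that $C_c^\infty$ is a core, and interpolate. Let $\Omega_{R-1}$ contain all the supports. Set
\[
Y(s)=\phi(g_1(s))\cdots\phi(g_n(s)),\qquad\zeta_s=Y(s)\rho_\ep^{1/2},\qquad\xi_s=\alpha_s(Y(0))\rho_\ep^{1/2}=\e^{\i sH}\zeta_0\e^{-\i sH}.
\]
Below, $o(1)$ refers to $\ep\to0$ at fixed $\eta$, uniformly in $s$. The constants in $O(\eta)$ depend only on $t$ and the $f_j$.

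We split $[H,Y(s)]$ into its parts. The term $H_\partial$ commutes with $Y(s)$. The one-particle part $H_0$ of $H$ is the second quantization of $h_\ep=\nabla^*\nabla+v_\ep$, and $\|h_\ep J_\ep g-J_\ep hg\|\to0$ for $g\in C_c^\infty$. Hence, in operator norm,
\be\label{eq:free}
\|Y'(s)-\i[H_0,Y(s)]\|\le O(\eta)+o(1).
\ee
In $[W,Y(s)]$ only the $W_x$ with $\ep x\in\Omega_R$ contribute. For any $\xi$, \eqref{eq:pair} therefore gives
\begin{align}
\ep^{-2}\bigl|\langle\xi,[W,Y(s)]\rho_\ep^{1/2}\rangle\bigr|&\le C\,\P_\xi(R)^{1/2}\P_{\zeta_s}(R)^{1/2}+C\,\P_{Y(s)^*\xi}(R)^{1/2}\P_{\rho_\ep}(R)^{1/2}\nonumber\\
&\le o(1)\bigl(\E_\xi(R+1)+\|\xi\|_2^2\bigr)^{1/2}.\label{eq:int}
\end{align}
In the second line we used Lemma~\ref{lem:phi} and Propositions~\ref{prop:E} and~\ref{prop:P}. These show that $\P_{\zeta_s}(R)$ and $\P_{\rho_\ep}(R)$ tend to zero.

The operator $Y(0)$ is a multiple of a unitary. So the state $\xi_s\xi_s^*/\|\zeta_0\|_2^2$ has the same entropy as $\rho_\ep$. Its energy does not depend on $s$ and exceeds that of $\rho_\ep$ by
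\[
\|\zeta_0\|_2^{-2}\,\langle\zeta_0,[H,Y(0)]\rho_\ep^{1/2}\rangle .
\]
This is bounded as $\ep\to0$, because $\|[H_0,Y(0)]\|$ is bounded and by \eqref{eq:int} with $\xi=\zeta_0$. Proposition~\ref{prop:E} now shows that $\E_{\xi_s}(R+1)$ is bounded, uniformly in $\ep$ and $s$.

Since $H$ commutes with $\rho_\ep^{1/2}$, \eqref{eq:free} and \eqref{eq:int} give
\[
\frac{\d}{\d s}\langle\xi_s,\zeta_s\rangle=\bigl\langle\xi_s,\bigl(Y'(s)-\i[H,Y(s)]\bigr)\rho_\ep^{1/2}\bigr\rangle=O(\eta)+o(1).
\]
Furthermore $\xi_0=\zeta_0$, $\|\xi_t\|_2=\|\zeta_0\|_2$, and $\|\zeta_t\|_2=\prod_j\|J_\ep g_j(t)\|=\|\zeta_0\|_2+O(\eta)+o(1)$. Thus $\|\xi_t-\zeta_t\|_2^2=O(\eta)+o(1)$. As $\|Y(s)-X(s)\|=O(\eta)$ and $\eta$ is arbitrary, the claim follows.
\end{proof}

Let $Z$ be a product of operators $\phi(f_j)$, and let $Z'$ be the product of the $\phi(\e^{-\i th}f_j)$. Applying Proposition~\ref{prop:dyn} to $Z'$ and to $\phi(f)Z'$ gives
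\[
\bigl\|\bigl(\alpha_t(\phi(f))-\phi(\e^{\i th}f)\bigr)Z\rho_\ep^{1/2}\bigr\|_2\to0 .
\]
Working from right to left, we conclude that in the trace in Theorem~\ref{thm:1}(i) each $\alpha_{t_j}(a_\ep^\#(f_j))$ may be replaced by $a_\ep^\#(\e^{\i t_jh}f_j)$, with total error $o(1)$.

\subsection{Identification of the state}

Since $\|a_\ep(f)\|\le\|f\|$ and $L^2$ is separable, every sequence $\ep\to0$ has a subsequence along which the expectations of all monomials in the $a_\ep^\#(f)$ converge. The limit $\omega'$ respects the anticommutation relations, because $\langle J_\ep f,J_\ep g\rangle\to\langle f,g\rangle$. It remains to show that $\omega'=\omega$ on even monomials.

Let $\sigma_\ep(y)=(1+\e^{\beta_\ep y})^{-1}$ and $\sigma(y)=(1+\e^{\beta y})^{-1}$, understood as $\mathbf 1_{y<0}$ at zero temperature. If $[H,X]=yX$, cyclicity of the trace gives, for every $Z$,
\be\label{eq:KMS}
\tr\rho_\ep XZ=\sigma_\ep(y)\tr\rho_\ep(XZ+ZX).
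\ee
For $\beta_\ep=\infty$ this holds when $y\ne0$, since $\rho_\ep X=0$ if $y>0$ and $X\rho_\ep=0$ if $y<0$.

Take $k\in C_c^\infty(\R)$, supported away from $0$ if $\beta=\infty$, and write $k(y)=\int\check k(t)\e^{\i ty}\d t$. Decompose $X=a_\ep^*(f)$ into eigenvectors of $[H,\cdot\,]$. Then \eqref{eq:KMS} gives
\[
\int\check k(t)\tr\bigl[\rho_\ep\alpha_t(X)Z\bigr]\d t=\int(\sigma_\ep k)^{\vee}(t)\tr\bigl[\rho_\ep\bigl(\alpha_t(X)Z+Z\alpha_t(X)\bigr)\bigr]\d t .
\]
Here $(\sigma_\ep k)^\vee\to(\sigma k)^\vee$ in $L^1$. Let $Z$ be a monomial. By the previous subsection and dominated convergence,
\[
\omega'\bigl(a^*(k(h)f)Z\bigr)=\omega'\bigl(a^*(Kk(h)f)Z+Za^*(Kk(h)f)\bigr).
\]
Now let $k(h)\to1$ strongly. For $\beta=\infty$ this is possible because $0$ is not an eigenvalue of $h$. We obtain
\[
\omega'\bigl(a^*(f)Z\bigr)=\omega'\bigl(a^*(Kf)Z+Za^*(Kf)\bigr).
\]
For $Z$ odd and normally ordered, evaluating the anticommutator gives the Laplace expansion of the determinant in \eqref{eq:Wick}. By induction, \eqref{eq:Wick} holds for $\omega'$ whenever $n+m$ is even and $n\ge1$. The case $n=0$ follows by complex conjugation. This proves part~(i).

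\subsection{Convergence of the point process}

Let $\chi:\R^d\to[0,1]$ be any smooth function supported in $\Omega_{R-1}$, and put
\be\label{eq:G}
G=\prod_x\bigl(1-\chi^2(\ep x)n_x\bigr),\qquad\text{so that}\qquad\tr\rho_\ep G=\mathbb E\prod_{r\in\ep\mathcal X_\ep}\bigl(1-\chi^2(r)\bigr).
\ee
Let $e_k$ be the orthonormal Dirichlet eigenfunctions of $\nabla^*\nabla$ on the sites of $\Omega_R$. They are products of sines labeled by multi-indices $k$. For fixed $k$, $\|\chi e_k-J_\ep(\chi\hat e_k)\|\to0$, where $\hat e_k$ is the corresponding Dirichlet eigenfunction on $\Omega_R$. Define
\[
G_N=\sum_{S\subset\{1,\dots,N\}^d}(-1)^{|S|}\Bigl(\prod_{k\in S}c(\chi e_k)\Bigr)^*\prod_{k\in S}c(\chi e_k).
\]
The projectors $\Pi_k=c(e_k)^*c(e_k)$ commute. By Lemma~\ref{lem:loc}, for every state $\rho$,
\[
\tr\rho G=\tr\rho_\chi\prod_k(1-\Pi_k),\qquad\tr\rho G_N=\tr\rho_\chi\prod_{k\in\{1,\dots,N\}^d}(1-\Pi_k).
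\]
Hence $0\le G_N-G\le1$, and $\tr\rho(G_N-G)$ is at most the sum of $\tr\rho_\chi\Pi_k$ over the omitted $k$. The corresponding eigenvalues are at least $cN^2/R^2$. Consequently, for every $\xi$,
\be\label{eq:GN}
\|(G_N-G)\xi\|_2^2\le\langle\xi,(G_N-G)\xi\rangle\le C_\chi N^{-2}\E_\xi(R).
\ee

By part (i) and Fatou's lemma, $\sum_k\langle\chi\hat e_k,K\chi\hat e_k\rangle\le\limsup_{\ep\to0}\E_{\rho_\ep}(R)<\infty$. So $\chi K\chi$ is trace-class. Part (i) also gives
\[
\tr\rho_\ep G_N\to\det\bigl[\delta_{k,l}-\langle\hat e_k,\chi K\chi\hat e_l\rangle\bigr]_{k,l\in\{1,\dots,N\}^d}.
\]
Letting $N\to\infty$ and using \eqref{eq:GN} and Proposition~\ref{prop:E}, we find $\tr\rho_\ep G\to\det(1-\chi K\chi)$.

The processes $\ep\mathcal X_\ep$ are tight by Proposition~\ref{prop:E}, and the functionals \eqref{eq:G} determine the law of a point process. This proves part~(ii).\qed

\section{Proof of Theorem~\ref{thm:2}}\label{sec:5}

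In view of Theorem~\ref{thm:1}(ii), we only need to exclude particles far to the right.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Apply Lemma~\ref{lem:basic} to $\rho=\rho_\ep$ with $A=1-\chi^2$ and $B=\chi$. As in \eqref{eq:annulus}, only sites near $[0,1]$ contribute to $\mathcal T+\mathcal W$. Hence $\mathcal T+\mathcal W\le C\E_{\rho_\ep}(2)\le C$.

Let $q(x)=\ep x$ on $\Lambda'=\{x\in\Lambda:x\ge0\}$. The assumption on $V$ gives $\mathcal V\ge c_0\|q^{1/2}\chi\psi\|^2$. By \eqref{eq:ent}, with $m=0$ and $\tau$ a small constant, the entropy term in \eqref{eq:basic} is at most
\[
\delta\|\nabla(\chi\psi)\|^2+\tfrac12c_0\|q^{1/2}\chi\psi\|^2+C .
\]
Therefore $\|q^{1/2}\chi\psi\|^2\le C$, which implies
\be\label{eq:tail}
\mathbb E\,\#\bigl(\ep\mathcal X_\ep\cap[R,\infty)\bigr)\le C/R,\qquad R\ge1 .
\ee
The process with kernel $K_\beta$ has infinitely many points, a largest point, and no fixed atoms. So \eqref{eq:tail} and Theorem~\ref{thm:1}(ii) give the convergence of the $k$ largest points and of the distribution function of the first one.\qed

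\section{Proof of Theorem~\ref{thm:3}}\label{sec:6}

\subsection{Reduction to a finite system}

A partition has $O(\sqrt{|\lambda|+1})$ corners, so $\mathsf A$ and $\mathsf W$ are infinitesimally bounded with respect to $|\lambda|$. Hence $\mathsf H$ is self-adjoint, the finitely supported vectors form a core, and $\e^{-s\mathsf H}$ is trace-class for $s>0$. The off-diagonal entries of $-\mathsf H$ are non-negative and the Young graph is connected. So $\e^{-s\mathsf H}$ has non-negative entries and the lowest eigenvalue is simple. Thus \eqref{eq:process} is well defined, also for $\beta_L=\infty$.

If $\beta_L=\infty$, we replace it by a finite value so large that the law of $(\lambda(s_j))_{j\le n}$ changes by $o(1)$ in total variation. We may thus assume $\beta_L<\infty$.

Identify $(\lambda,m)\in\mathbb Y\times\Z$ with the set $\{\lambda_i-i+1+m\}_{i\ge1}$, and let
\[
\widehat{\mathsf H}=\mathsf H+\tfrac12m(m+1)+(2+\bar U)Lm .
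\]
In the process defined by \eqref{eq:process} with $\widehat{\mathsf H}$ in place of $\mathsf H$, the shift $m$ is constant in time and independent of $\lambda(\cdot)$. Its law is a discrete Gaussian, and $m=-(2+\bar U)L+O(L^{1/6})$ in probability. Therefore the $i$-th particle, divided by $L^{1/3}$, equals $L^{-1/3}(\lambda_i-(2+\bar U)L)+o(1)$ in probability.

Compress $\widehat{\mathsf H}$ to the sets which contain all sites below $-M$ and none above $M$, and put $\Lambda=\{-M,\dots,M\}$. Such a set has $m+M+1$ particles in $\Lambda$. Up to constants, the sum of their positions is $|\lambda|+\frac12m(m+1)$. Their interaction energy, including that with the frozen particles, is $\mathsf W(\lambda)+\bar Um$, again up to a constant. So the compression of $L^{-1/3}\widehat{\mathsf H}$ is, up to a constant, the operator \eqref{eq:H} with $\ep=L^{-1/3}$ and $v_\ep(r)=r$. The term $H_\partial$ is a one-particle potential on the $b$ leftmost sites.

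As $M\to\infty$, the semigroups of the compressions converge strongly to that of $\widehat{\mathsf H}$, by monotone convergence of forms. The traces converge by the min-max principle, so the convergence holds in trace norm. We may therefore choose $M=M(L)>\ep^{-2}+b$ so that the compression changes the joint law at the times $s_j$ by $o(1)$. The case $n=1$ now follows from Theorem~\ref{thm:2}.

\subsection{Several times}

Let $G_1,\dots,G_n$ be of the form \eqref{eq:G}, and consider the entire function
\[
\Phi_\ep(z)=\tr\bigl[\rho_\ep\,\alpha_{zs_1}(G_1)\cdots\alpha_{zs_n}(G_n)\bigr].
\]
Its value at $z=\i$ is the expectation of the product of the multiplicative statistics $G_j$ at the times $s_j$. By \eqref{eq:tail}, it suffices to show that $\Phi_\ep(\i)$ has a limit independent of $U$.

First let $z$ be real. Call a family $\xi_\ep$ \emph{regular} if it has the following property. For every $\eta>0$ there is an even polynomial $Z$ in the $a^\#(g)$, $g\in C_c^\infty(\R)$, with
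\[
\limsup_{\ep\to0}\|\xi_\ep-Z_\ep\rho_\ep^{1/2}\|_2\le\eta,
\]
where $Z_\ep$ is $Z$ with $a$ replaced by $a_\ep$.

The maps $\xi\mapsto\e^{\i tH}\xi\e^{-\i tH}$ preserve regularity, by Proposition~\ref{prop:dyn}. So do the contractions $\xi\mapsto G_j\xi$. Indeed, $\E_{Z_\ep\rho_\ep^{1/2}}(R)$ is bounded by Lemma~\ref{lem:phi}, and \eqref{eq:GN} then lets us replace $G_j$ by a polynomial. The vector $\alpha_{zs_1}(G_1)\cdots\alpha_{zs_n}(G_n)\rho_\ep^{1/2}$ is obtained from $\rho_\ep^{1/2}$ by composing such maps, so it is regular. At each step the same polynomial can be chosen for any two given interactions. By Theorem~\ref{thm:1}(i), $\Phi_\ep(z)$ therefore converges for real $z$ to a limit independent of $U$.

H\"older's inequality for Schatten norms gives $|\Phi_\ep(z)|\le1$ for $0\le\operatorname{Im}z\le\beta_L/(s_n-s_1)$. For large $L$ this region contains a fixed strip with $\i$ in its interior. Let $\Psi$ be the difference of two functions $\Phi_\ep$, with possibly different $\ep$ and $U$. Then
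\[
\log|\Psi(\i)|\le\log2+\int_\R\log\tfrac12|\Psi|\,\d\mu,
\]
where $\mu$ is the harmonic measure of the strip at $\i$, restricted to $\R$. The integrand is non-positive and tends to $-\infty$ pointwise as both values of $\ep$ tend to $0$. So $\Psi(\i)\to0$ by Fatou's lemma. Hence $\Phi_\ep(\i)$ converges, and its limit does not depend on $U$.\qed

\end{document}
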